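# An elementary proof of the Neumann remainder bound for well-covered domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main theorem of Kombrink and Schmidt [KS] states that a well-covered domain with boundary of dimension $\delta\in[n-1,n)$ satisfies $N_N(t)\le C_W|\Omega|t^{n/2}+Mt^{\delta/2}$ for large $t$, with $M$ explicit. We give one self-contained proof for the whole range of $\delta$. It rests on a divergence identity and on differentiating the argument of a finite determinant. The case $\delta=n-1$ also removes the logarithm from Courant's remainder estimate on Lipschitz domains.

## 1. The theorem

Let $\Omega\subset\mathbb R^n$ be a bounded domain of diameter $L$. Let $N_N(t)$ and $N_D(t)$ count its Neumann and Dirichlet eigenvalues $\le t$. Write $\omega_n$ for the volume of the unit ball, and put
$$C_W=(2\pi)^{-n}\omega_n,\qquad \Omega_\varepsilon=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<\varepsilon\}.$$

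We use only the following part of the definition of a *well-covered* domain [KS, Definitions 3.1 and 3.4]. There are positive constants $\varepsilon_0,C,\mu,c_d,c_L,c_I,c_E,\beta_0$ such that, for every $\varepsilon\le\varepsilon_0$:

1. Up to a null set, $\Omega_\varepsilon$ is covered by at most $C\varepsilon^{-\delta}$ domains $G\subset\Omega$ of diameter at most $c_d\varepsilon$. No point lies in more than $\mu$ of them.
2. Each $G$ is foliated by unit-speed paths $\gamma:(0,\ell_\gamma)\to G$, and its volume element is $\beta(\gamma,s)\,ds\,d\gamma$. For some $r_G>0$,
$$r_G\le\ell_\gamma\le c_L\varepsilon,\qquad \beta\ge\beta_0\ \text{ a.e.},\qquad \int_0^{\ell_\gamma}\beta\,ds\le c_I\varepsilon .$$
3. The first nontrivial Neumann eigenvalue of $E_G=\{\gamma(s):0<s<r_G\}$ is at least $c_Er_G^{-2}$.

In the theorem of [KS], the exponent $\delta$ is the upper inner Minkowski dimension of $\partial\Omega$. We need it only as the exponent in condition 1. Put
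$$a=\max\Big\{1+c_d,\ \sqrt{2\mu c_Ic_L(1+c_E^{-1})/\beta_0}\Big\},\qquad V=C\omega_na^n+2nL^\delta+L^n\varepsilon_0^{\delta-n}.$$

**Theorem.** *Let $\Omega$ be well-covered with $n-1\le\delta<n$. Then its Neumann spectrum is discrete, and*
$$N_N(t)\le C_W|\Omega|\,t^{n/2}+Mt^{\delta/2}\qquad\text{for all }t\ge t_0:=(2a\varepsilon_0)^{-2},$$
*where*
$$M=C(2a)^\delta+80(n+1)(6a)^{n+1}\omega_n^{-1}V+2(10n)^4V .$$

### Earlier work

Courant [C] obtained a remainder $O(t^{(n-1)/2}\log t)$ in Weyl's law by bracketing with cubes. For $\delta>n-1$ this method gives $O(t^{\delta/2})$. See Lapidus [La] for domains with an extension property, Netrusov and Safarov [NS] for rough graph domains, and [KS, Remark 3.11] for well-covered domains.

At $\delta=n-1$, bracketing loses a logarithm. Seeley [Se] removed it for smooth domains. For Lipschitz domains it is present in the best general bounds I know [NS, JL].

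The full range $n-1\le\delta<n$ is stated in [KS, Theorem 3.10]. The proof there builds a polyhedron from Whitney cubes, bounds its surface area, and shows that almost all of its billiard trajectories are nonperiodic. It then invokes the two-term asymptotics of Ivrii and Vassiliev. Those asymptotics concern a fixed polyhedron as $t\to\infty$, whereas the polyhedron used depends on $t$ and has faces of size $t^{-1/2}$. The required uniformity is not proved there, and I know of no earlier complete proof for $\delta=n-1$.

### What is new

The proof below treats all $\delta$ at once, including the endpoint, and gives explicit $M$ and $t_0$. It needs no Whitney decomposition, lattice-point count, billiards or microlocal analysis. It quotes no eigenvalue asymptotics and no lemma of [KS].

Our formula for $M$ differs from the one in [KS, §4], which comes from the non-uniform step just described. Ours is not optimised, and I do not claim that it is numerically as small.

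Several ideas are borrowed:

- The estimate along paths in Lemma 1 condenses an argument of [NS, KS].
- The splitting in §2 is Friedlander's [F]; see also [Sa, SF].
- Section 3 combines a Rellich–Morawetz identity [ML] with a standard dimension count [Li].
- The phase in §4 is a variant of the matrix Prüfer angle [A]. Tang and Wang [TW] recently bounded a different phase by area to prove Pólya's Dirichlet inequality for simply connected planar domains.

## 2. Reduction to two estimates

Translate $\Omega$ into the cube $Q=(0,L)^n$. For $x\in Q$ put $d(x)=\operatorname{dist}(x,\partial\Omega\cup\partial Q)$. On $\Omega$ this is the distance to $\partial\Omega$.

**Lemma 1.** *(a) For $\varepsilon\le\varepsilon_0$ there is a subspace of $H^1(\Omega)$, of codimension at most $C\varepsilon^{-\delta}$, on which*
$$\int_{\Omega_\varepsilon}u^2\le(a\varepsilon)^2\int_{\Omega_{a\varepsilon}}|\nabla u|^2 .$$
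*(b) For all $r>0$, we have $|\{x\in Q:d(x)<r\}|\le Vr^{n-\delta}$.*

*Proof.* (a) For $u$ smooth in $G$, Cauchy–Schwarz along $\gamma$ gives
$$u(\gamma(s))^2\le2u(\gamma(s'))^2+2c_L\varepsilon\int_\gamma|\nabla u|^2 .$$
Average over $s'\in(0,r_G)$ and integrate against $\beta\,ds\,d\gamma$:
$$\int_Gu^2\le\frac{2c_I\varepsilon}{\beta_0}\Big(\frac1{r_G}\int_{E_G}u^2+c_L\varepsilon\int_G|\nabla u|^2\Big).$$
By density this holds on $H^1(G)$. If $\int_{E_G}u=0$, condition 3 and $r_G\le c_L\varepsilon$ bound the right side by $\mu^{-1}(a\varepsilon)^2\int_G|\nabla u|^2$. Impose this one linear condition for each $G$ that meets $\Omega_\varepsilon$, and sum. All these $G$ lie in $\Omega_{a\varepsilon}$.

(b) For $r>\varepsilon_0$, use $|Q|=L^n$. For $r\le\varepsilon_0$, the closures of the sets $G$ at scale $r$ cover $\partial\Omega$. So at most $Cr^{-\delta}$ balls of radius $ar$ cover the $r$-neighbourhood of $\partial\Omega$. The points of $Q$ within $r$ of $\partial Q$ have volume at most $\min\{2nL^{n-1}r,L^n\}\le2nL^\delta r^{n-\delta}$. ∎

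Dilating $\Omega$ by $\sqrt t$ turns the energy $t$ into $1$. It multiplies $C$ and $V$ by $t^{\delta/2}$, multiplies $\varepsilon_0$ by $\sqrt t$, and leaves $a$ unchanged. We may therefore work with
$$t=1,\qquad \varepsilon:=\frac1{2a}\le\varepsilon_0,\qquad q(u)=\int_\Omega\big(|\nabla u|^2-|u|^2\big).$$
Since $\delta\ge n-1$, Lemma 1(b) gives
$$|\{x\in Q:d(x)<r\}|\le Vr\qquad(r\ge1).\tag{1}$$
If $n=1$, then $\Omega$ is an interval, so $N_N(1)\le C_W|\Omega|+1\le C_W|\Omega|+C\varepsilon^{-\delta}$. Assume from now on that $n\ge2$.

For a subspace $\mathcal X\subset H^1(\Omega)$, let $\operatorname{ind}\mathcal X$ be the supremum of the dimensions of its subspaces on which $q$ is negative definite. It does not change under complexification. Let
$$\mathcal H=\{h\in H^1(\Omega):\Delta h+h=0\}.$$

**Proposition 2.** $\operatorname{ind}\mathcal H\le C(2a)^\delta+80(n+1)(6a)^{n+1}\omega_n^{-1}V$.

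**Proposition 3.** $\operatorname{ind}H^1_0(\Omega)\le C_W|\Omega|+2(10n)^4V$.

*Proof of the theorem.* The space $\mathcal H$ is the $q$-orthogonal complement of $H_0^1$. If $1$ is not a Dirichlet eigenvalue, the Fredholm alternative gives $H^1=H^1_0\oplus\mathcal H$. Hence
$$\operatorname{ind}H^1=\operatorname{ind}H_0^1+\operatorname{ind}\mathcal H\le C_W|\Omega|+M .$$
By the min–max principle, the left side is the dimension of the Neumann spectral subspace for $[0,1)$.

Undoing the dilation gives the asserted bound for the spectral subspace of $[0,t)$, whenever $t\ge t_0$ lies outside the discrete Dirichlet spectrum. So the Neumann spectrum is discrete, and limits from the right give the theorem for every $t\ge t_0$. ∎

Both propositions use the following form of Bessel's inequality. Let $u_1,\dots,u_N$ be orthonormal for a positive definite form $S$, and let $\ell$ be a linear functional on their span. Then
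$$|\ell(u)|^2\le c\,S(u)\ \text{ on the span}\quad\Longrightarrow\quad\sum_j|\ell(u_j)|^2\le c.\tag{2}$$
To see this, take $u=\sum_j\overline{\ell(u_j)}\,u_j$.

## 3. Proof of Proposition 2

In this section functions are real. Let $U\subset\mathcal H$ be finite-dimensional, with $q$ negative definite on $U$. After giving up at most $C(2a)^\delta$ dimensions, we may assume that the inequality of Lemma 1(a) holds on $U$. Let $Z=\Omega_2\setminus\Omega_\varepsilon$. For $h\in U$ put
$$e=|\nabla h|^2+h^2,\qquad X=\int_Zh^2,\qquad Y=\int_{\Omega_1}|\nabla h|^2 .$$
Thus $\int_{\Omega_\varepsilon}h^2\le Y/4$. We shall bound $h^2$ pointwise on $Z$ by a multiple of $X$.

**Energy near the boundary.** Let $\psi=\min\{1,(2-d)_+\}$. Since $(1-\psi^2)h\in H_0^1$,
$$0\ge q(h)=q(h,\psi^2h)=\int_\Omega|\nabla(\psi h)|^2-\int_\Omega(\psi^2+|\nabla\psi|^2)h^2\ge\tfrac34Y-2X .$$
The first inequality is strict for $h\neq0$, so $X$ is positive definite on $U$. Also
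$$\int_{\Omega_1}e\le\tfrac54Y+X\le5X.\tag{3}$$

**A pointwise bound.** Take any point of $Z$ as the origin, and put
$$F=\big(2x\cdot\nabla h+(n-1)h\big)\nabla h+\big(h^2-|\nabla h|^2\big)x .$$
Differentiating and using $\Delta h=-h$ gives $\operatorname{div}F=e$. The vector $2(x\cdot\nabla h)\nabla h-|\nabla h|^2x$ has length $|x||\nabla h|^2$, so $|F|\le(|x|+\frac{n-1}2)e$. Hence $J=F/(|x|+n)$ satisfies
$$|J|\le e,\qquad \operatorname{div}J\ge\frac{e}{|x|+n}-\frac{|F|}{(|x|+n)^2}\ge\frac{(n+1)\,e}{2(|x|+n)^2}.$$

Let $\rho=\varepsilon/3=1/(6a)$, and let $\chi=(\min\{d,1\}-\rho)_+$ on $\Omega$. This function has compact support in $\Omega$, and $\chi\ge\rho$ on the ball $K=\{|x|<\rho\}$. By (3),
$$\frac{\rho}{2(n+1)}\int_Kh^2\le\int_\Omega\chi\operatorname{div}J=-\int_\Omega\nabla\chi\cdot J\le\int_{\Omega_1}e\le5X .$$

The rotational averages of $h$ and of $h(0)\cos x_1$ coincide near $0$, because both are regular radial solutions with the same value at $0$. So $\int_Kh=h(0)\int_K\cos x_1$. Since $\cos x_1\ge\frac12$ on $K$,
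$$h(0)^2\le\frac4{|K|}\int_Kh^2\le\Lambda X,\qquad\Lambda=\frac{40(n+1)}{\omega_n\rho^{n+1}} .$$

**Counting.** Let $(h_j)$ be an $X$-orthonormal basis of $U$. By (2), $\sum_jh_j^2\le\Lambda$ on $Z$. Integrating over $Z$ and using (1) gives $\dim U\le\Lambda|Z|\le2\Lambda V$. ∎

## 4. Proof of Proposition 3

We sweep a hyperplane across $\Omega$ and follow a phase. Each negative direction of $q$ contributes $\pi$ to this phase, and the speed of the phase is bounded in terms of the current slice.

Let $m=n-1$. For $\xi\in\mathbb R^m$ put
$$B=1-|\xi|^2,\qquad b=\sqrt{B_+},\qquad w=2b-B .$$
Then $w\ge\max\{b,|B|\}$ and $\int b=\omega_n/2$. We use the convention $0/0=0$ and write $\hat k(\xi)=\int k(z)e^{-i\xi\cdot z}dz$. The following mollification estimate is proved in §5.

**Lemma 4.** *For each $r\ge0$ there is a real function $p_r=B\,\hat k_r$, with $k_r$ continuous and supported in $\{|z|\le r\}$, such that*
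$$(2\pi)^{-m}\int_{\mathbb R^m}\frac{(b-p_r)^2}{w}\le\frac{(10n)^4}{\pi}\min\{1,r^{-6/5}\}.$$

**Slices.** Write $x=(s,y)\in(0,L)\times T$, where $T=(0,L)^m$, and let $A_s=\{y:(s,y)\in\Omega\}$. Fix $\theta\in[0,2\pi/L)^m$. The functions $L^{-m/2}e^{i\xi\cdot y}$, for $\xi\in\theta+\frac{2\pi}L\mathbb Z^m$, form an orthonormal basis of $L^2(T)$.

Let $f(D)$ be the operator that multiplies each of these functions by $f(\xi)$, and put $[f]=L^{-m}\sum_\xi f(\xi)$. For $f\ge0$, the mean of $[f]$ over $\theta$ is $(2\pi)^{-m}\int f$.

For $v\in C_c^\infty(T)$ we have $B(D)v=v+\Delta_yv$. Cauchy–Schwarz applied to the Fourier series gives
$$|b(D)v(y)|^2\le[b]\,\langle b(D)v,v\rangle,\qquad |(b-p_r)(D)v(y)|^2\le\Big[\frac{(b-p_r)^2}w\Big]\langle w(D)v,v\rangle.\tag{4}$$

**The phase.** By density, it suffices to bound the dimension $N<\infty$ of a complex space $U\subset C_c^\infty(\Omega)$ on which $q$ is negative definite. Fix $\tau>0$. For $0\le s\le L$, define Hermitian forms on $U$ by
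$$P_s(u)=\int_{\{x_1<s\}}\big(|\nabla u|^2-|u|^2\big)-\tfrac12q(u),\qquad S_s(u)=\langle b(D)u,u\rangle-\tau q(u).$$
Here and below, multipliers, inner products and norms refer to the slice $u(s,\cdot)\in L^2(T)$. Both forms are smooth in $s$, and $S_s$ is positive definite.

Let $\lambda_1(s),\dots,\lambda_N(s)$ be the eigenvalues of $P_s$ relative to $S_s$, and put
$$\Phi(s)=-\sum_j\arctan\lambda_j(s).$$
Every $\lambda_j$ equals $1/(2\tau)$ at $s=0$ and $-1/(2\tau)$ at $s=L$. Therefore
$$\Phi(L)-\Phi(0)=2N\arctan\frac1{2\tau}\longrightarrow\pi N\qquad(\tau\to0).\tag{5}$$

**Its derivative.** In any fixed basis of $U$, the function $\Phi$ is a continuous argument of $\det(S_s-iP_s)\neq0$, so it is smooth. Fix $s$ and take an $S_s$-orthonormal eigenbasis $(u_j)$. Jacobi's formula for the derivative of a determinant gives
$$\Phi'(s)=\sum_j\operatorname{Im}\frac{S_s'(u_j)-iP_s'(u_j)}{1-i\lambda_j}=\sum_j\frac{\lambda_jS'_s(u_j)-P'_s(u_j)}{1+\lambda_j^2},$$
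where
$$S_s'(u)=2\operatorname{Re}\langle b(D)u,\partial_su\rangle,\qquad P_s'(u)=\|\partial_su\|^2-\langle B(D)u,u\rangle .$$
Since $\partial_su$ vanishes off $A_s$, completing the square yields
$$\lambda S_s'(u)-P_s'(u)\le\lambda^2\int_{A_s}|b(D)u|^2+\langle B(D)u,u\rangle .$$
Put $R(u)=\langle B(D)u,u\rangle-\int_{A_s}|b(D)u|^2$. Then
$$\Phi'(s)\le\int_{A_s}\sum_j|b(D)u_j|^2+\sum_j\frac{R(u_j)}{1+\lambda_j^2}.\tag{6}$$
By (2) and (4), the first term is at most $[b]\,|A_s|$. This will be the Weyl term.

**The error term.** The second term in (6) is at most the trace of the positive part of $R$ relative to $S_s$. This trace is $\sum_kR(v_k)$, where the $v_k$ are $S_s$-orthonormal eigenvectors of $R$ spanning its positive spectral subspace. Since $B\le b^2$,
$$R(v_k)\le\int_{T\setminus A_s}|b(D)v_k|^2 .$$

Let $v$ be in the span of the $v_k$. Then $\langle B(D)v,v\rangle\ge R(v)\ge0$, and so $\langle w(D)v,v\rangle\le2S_s(v)$.

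Let $y\in T\setminus A_s$ and $r=d(s,y)$. The open ball of radius $r$ about $y$ lies in $T\setminus A_s$, where $v(s,\cdot)$ vanishes. Hence
$$p_r(D)v(y)=\int_{|z|<r}k_r(z)\,(v+\Delta_yv)(s,y-z)\,dz=0 .$$
So (4) gives $|b(D)v(y)|^2\le2[(b-p_r)^2/w]\,S_s(v)$. Applying (2) to the $v_k$, we conclude that
$$\Phi'(s)\le[b]\,|A_s|+2\int_{T\setminus A_s}\Big[\frac{(b-p_{d(s,y)})^2}{w}\Big]dy .$$

**Conclusion.** Integrate over $s$, let $\tau\to0$ using (5), and average over $\theta$. By Lemma 4,
$$\pi N\le\frac{\omega_n|\Omega|}{2(2\pi)^{m}}+\frac{2(10n)^4}{\pi}\int_Q\min\{1,d^{-6/5}\}\,dx .$$
The last integral equals $\frac65\int_1^\infty r^{-11/5}|\{d<r\}|\,dr$, which is at most $6V$ by (1). Dividing by $\pi$ and using $12/\pi^2<2$ gives $N\le C_W|\Omega|+2(10n)^4V$. ∎

## 5. Proof of Lemma 4

For $r<1$, take $p_r=0$ and use $b^2/w\le b$. For $r\ge1$ we truncate $b/B$ near the unit sphere and then mollify it. Put
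$$\eta=r^{-4/5},\qquad B_\eta=\max\{B,\eta\},\qquad g=B_+B_\eta^{-3/2},\qquad\sigma=m\omega_m .$$
Polar coordinates and the inequality $B\ge1-|\xi|$ on the unit ball show that $\int_{|\xi|<1}f(B)\le\sigma\int_0^1f$ for every nonincreasing $f\ge0$.

**Truncation.** We have $Bg=b$ except where $0<B<\eta$, and there $0\le Bg\le b$. Hence
$$\int\frac{(b-Bg)^2}w\le\int_{\{0<B<\eta\}}b\le\sigma\eta^{3/2}=\sigma r^{-6/5}.\tag{7}$$

**Translation.** The function $g$ is Lipschitz and supported in the closed unit ball, with $|\nabla g|\le2B_\eta^{-3/2}$. Let $\zeta\in\mathbb R^m$. Since $1/r\le\eta\le1$, for $|\xi|\le1$ and $0\le\alpha\le1$ we have
$$|B(\xi-\alpha\zeta/r)|\le B(\xi)+2\eta|\zeta|+\eta|\zeta|^2\le(1+|\zeta|)^2B_\eta(\xi).$$
Now use $B^2/w\le|B|$, integrate $\nabla g$ along segments, and note that $\int_{|\xi|<1}B_\eta^{-2}\le2\sigma/\eta$. This gives
$$\begin{aligned}\int\frac{B^2}{w}\big(g(\xi+\zeta/r)-g(\xi)\big)^2d\xi&\le\frac{|\zeta|^2}{r^2}\int_0^1\!\!\int|B(\xi-\alpha\zeta/r)|\,|\nabla g(\xi)|^2\,d\xi\,d\alpha\\&\le8\sigma|\zeta|^2(1+|\zeta|)^2r^{-6/5}.\end{aligned}\tag{8}$$

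**Averaging.** Let $\phi(z)=\prod_{i=1}^m\cos^2(\pi\sqrt m\,z_i)$ on the cube $|z_i|\le1/(2\sqrt m)$, and let $\phi=0$ elsewhere. Then $\phi\in H^2(\mathbb R^m)$ is even and supported in $\{|z|\le\frac12\}$. Let $\zeta$ be a random vector with density proportional to $\hat\phi^{\,2}$. By Plancherel's theorem,
$$\mathbb E\,\zeta_i^4=\|\partial_i^2\phi\|^2/\|\phi\|^2=16\pi^4m^2/3 .$$
So $\mathbb E|\zeta|^4\le(5m)^4$ and $\mathbb E(1+|\zeta|)^4\le(5n)^4$. Define
$$p_r(\xi)=B(\xi)\,\mathbb E\,g(\xi+\zeta/r).$$
The expectation is the convolution of $g$ with a multiple of $\hat\phi(r\xi)^2$. Its inverse Fourier transform $k_r$ is therefore continuous and supported in $\{|z|\le r\}$. By Jensen's inequality, (7) and (8),
$$\int\frac{(b-p_r)^2}w\le2\sigma r^{-6/5}\,\mathbb E\big(1+8|\zeta|^2(1+|\zeta|)^2\big)\le16\sigma(5n)^4r^{-6/5}.$$
Finally, $\omega_m\le2^m$ gives $(2\pi)^{-m}\sigma\le m\pi^{-m}\le1/\pi$. ∎

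This completes the proof of the theorem.

## 6. A consequence for Lipschitz domains

**Corollary.** *On every bounded Lipschitz domain, both $N_N(t)$ and $N_D(t)$ equal $C_W|\Omega|t^{n/2}+O(t^{(n-1)/2})$.*

*Proof.* The argument above used well-coveredness only through Lemma 1, and for $n\ge2$ it did not use connectedness. Lemma 1 holds with $\delta=n-1$, and suitable $C$, $V$ and $a\ge1$, on every bounded Lipschitz open set. Indeed, its boundary layer is covered with bounded overlap by $O(\varepsilon^{1-n})$ uniformly bi-Lipschitz images of a cube of side $\varepsilon$.

So the Neumann upper bound holds for $\Omega$ and for $Q'\setminus\overline\Omega$, where $Q'$ is an open cube containing $\overline\Omega$. By the min–max principle, the sum of their Neumann counting functions is at least that of $Q'$, which is at least $C_W|Q'|t^{n/2}$. This gives the Neumann lower bound for $\Omega$. Finally, Proposition 2 and the splitting in §2 give $0\le N_N(t)-N_D(t)=O(t^{(n-1)/2})$. The case $n=1$ is explicit. ∎
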